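\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tcolorbox,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{rem}[thm]{Remark}
\newtcolorbox{resultbox}{colback=white,colframe=cyan,fonttitle=\bfseries,title=Theorem,sharp corners}

\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}\newcommand{\bF}{\mathbf F}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\fA}{\mathfrak A}
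\newcommand{\one}{\mathbf 1}\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Sup}{\operatorname{Sup}}
\newcommand{\ket}[1]{|#1\rangle}\newcommand{\kb}[2]{|#1\rangle\langle#2|}

\title{Symmetry Defects and Group Cohomology States in the Trivial Phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that distinct group cohomology classes need not give distinct symmetry protected phases. For a finite group $G$ and a class $z\in H^{d-3}(G,\Z)$, we join the $d$-dimensional Chen--Gu--Liu--Wen Hamiltonian with cocycle $\frac13P^1z$ to a paramagnet. The path consists of symmetric, finite range, uniformly gapped Hamiltonians with finite dimensional sites. This trivializes a nonzero class in $H^7(\Z_3\times\Z_3,U(1))$, as well as nonzero classes in every dimension $d\geq6$, and confirms on the lattice a prediction of the cobordism classification. The proof assembles networks of symmetry defects into a spectrum and reads off a $k$-invariant from the permutation defects of three copies of an $E_8$ state.
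\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The standard examples of bosonic symmetry protected topological (SPT) order come from the seminal paper \cite{CGLW}. It attaches a commuting projector Hamiltonian $H_\nu$ on $\Z^d$ to each cocycle $\nu\in Z^{d+1}(G,U(1))$, and it proposes that SPT phases are labelled by the class of $\nu$. Part of this proposal is that different classes give different phases. Rigorous indices confirm this in low dimensions; see \cite{Oga,Sop21} for $d=2$. It is often taken for granted in every dimension, for instance in the introduction of \cite{BDDC}.

Field theory suggests otherwise. Thom found homology classes that are not represented by any manifold \cite{Tho}. Dually, there are nonzero cocycles whose action is trivial on every closed oriented manifold, and the cobordism classification predicts that the corresponding phases are trivial \cite{Kap,FH}. The relation to Thom's examples is studied further in \cite{STZ}. However, the prediction assumes that a lattice phase is determined by partition functions on smooth manifolds, and this has not been proved. To our knowledge, it has remained open whether any $H_\nu$ with $[\nu]\neq0$ can actually be deformed to a paramagnet. In this manuscript we show that it can. Write $P^1$ for the first Steenrod power at the prime $3$. The precise statement is Theorem \ref{thm:main}.

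\begin{resultbox}
Let $G$ be a finite group, let $z\in H^{d-3}(G,\Z)$, and let $[\nu]=\frac13P^1z$. After adding finite dimensional ancillas, $H_\nu$ is connected to a paramagnet by a path of periodic, $G$-symmetric, finite range, uniformly gapped Hamiltonians.
\end{resultbox}

These classes are frequently nonzero, which gives the following consequence (Corollary \ref{cor:examples}).

\begin{resultbox}
For every $d\geq6$ there is a finite group $G$ for which the map from $H^{d+1}(G,U(1))$ to gapped $G$-symmetric phases is not injective. For $d=6$ one may take $G=\Z_3\times\Z_3$.
\end{resultbox}

Our starting point is the treatment of symmetry defects by Kawagoe, Vadnerkar and Wallick \cite{KVW}, which builds on \cite{EN,Mug}. There, an on-site symmetry is applied to only part of the lattice, the resulting domain wall is partly erased, and the associator of the leftover defects gives a cohomological invariant. We use this idea twice. First, we let a group element be chosen at every site, and we record the states carrying all of these defect networks at once. This turns the search for a symmetric circuit into a homotopy problem on $BG$. Second, we solve that problem using the associator of a single defect, the one for the cyclic permutation of three copies of an $E_8$ state.

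Several other ingredients are borrowed. That invertible states should form a spectrum, with structure maps given by pumps, and that symmetric phases should be maps out of $BG$, are ideas of Kitaev \cite{Kit}, developed in \cite{GJF}. Lattice constructions of such spectra appear in \cite{Kub,CGT,JST}. Superposing decorated domain walls goes back to \cite{CLV}. Cyclic permutations were used to detect chiral invertible states in \cite{Sop24}, and two dimensional automata with infinite dimensional sites were built from conformal nets in \cite{JST}. We prove the versions of these constructions that we need. The one computation we import is Bischoff's evaluation of the permutation anomaly of the $E_8$ net \cite{Bis}.

We comment on the scope of the result. Our path is obtained from an exact symmetric circuit with infinite dimensional ancillas (Theorem \ref{thm:circuit}). We do not decide whether an exact finite depth circuit exists with finite dimensional ancillas, which is the finer equivalence relation used in \cite{BDDC}. We also give no numerical bounds on the ancilla dimension, the range or the gap.

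The manuscript is organized as follows. Section \ref{sec:setting} contains the setting and the main results. In Section \ref{sec:families} we define families of defects and relate their homotopies to circuits. In Section \ref{sec:spectrum} we study the spectra that they form. Section \ref{sec:E8} treats the $E_8$ state, and Section \ref{sec:proofs} proves the main results. The theorems that we quote are stated in Appendix \ref{app}.

\section{Setting and main results}\label{sec:setting}

\subsection{Setup}

We give $\Z^d$ the $\ell^\infty$ metric and write $V^{+r}$ for the $r$-neighborhood of $V$. An object is \emph{periodic} if it is invariant under translation by $L\Z^d$ for some $L\geq1$. We write $\Z_3=\Z/3\Z$ and identify $U(1)$ with $\R/\Z$.

Let $\cT$ be the Kuhn triangulation of $\R^d$. Two points of $\Z^d$ are adjacent if their difference lies in $\pm\{0,1\}^d$, and the simplices are the sets of pairwise adjacent points. The coordinatewise order lists the vertices of a $d$-simplex as $S=(v_0,\dots,v_d)$, and we let $\epsilon(S)=\pm1$ be the resulting orientation.

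Let $G$ be a finite group. We place a spin $\C[G]$ at each site, on which $G$ acts by the left translations $\Lambda_g$. The uniform superposition is denoted $\ket+$.

\begin{defn}[\cite{CGLW}]
Let $\nu\colon G^{d+2}\to\R/\Z$ be a homogeneous cocycle and fix $g_*\in G$. Let $D_\nu$ be the diagonal circuit with gates
\begin{equation}\label{eq:gates}
\exp\big(2\pi i\,\epsilon(S)\,\nu(g_*,g_{v_0},\dots,g_{v_d})\big),
\end{equation}
one for each $d$-simplex $S$. We set $H_0=\sum_x(1-\kb++_x)$ and $H_\nu=D_\nu H_0D_\nu^*$.
\end{defn}

By the cocycle identity, changing $g_*$ alters the exponents by terms attached to $(d-1)$-simplices, and these cancel in pairs. Hence $\Ad D_\nu$ is independent of $g_*$ and commutes with the symmetry. The same cancellation shows that a coboundary acts as a circuit whose gates are each invariant.

\begin{defn}\label{def:trivial}
Add an ancilla $\C^N$ with trivial $G$-action at each site, and let $H_{\rm anc}=\sum_x(1-\kb00_x)$. We say that $H_\nu$ is \emph{in the trivial phase} if, for some $N$ and $L$, there is a norm continuous path of interactions from $H_\nu+H_{\rm anc}$ to $H_0+H_{\rm anc}$ such that:
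\begin{itemize}
\item all terms are $G$-invariant and have uniformly bounded range, and the interactions are $L\Z^d$-periodic;
\item on all sufficiently large tori $(\Z/nL\Z)^d$ the ground state is unique, and the gap is bounded below uniformly in $n$ and along the path.
\end{itemize}
\end{defn}

\subsection{Main results}

For $z\in H^{d-3}(G,\Z)$, we reduce $z$ modulo $3$ and apply $P^1$ to get a class in $H^{d+1}(G,\Z_3)$. We write $\frac13P^1z$ for its image under $\Z_3\cong\frac13\Z/\Z\subset\R/\Z$.

\begin{thm}\label{thm:main}
Let $G$ be finite, let $d\geq3$, and let $z\in H^{d-3}(G,\Z)$. If $\nu$ represents $\frac13P^1z$, then $H_\nu$ is in the trivial phase.
\end{thm}

\begin{thm}\label{thm:circuit}
Under the same assumptions, add finitely many ancillas $\ell^2(\N)$ with trivial $G$-action at each site. Then a periodic finite depth circuit with $G$-invariant gates takes $\ket+\otimes\ket0$ to $D_\nu\ket+\otimes\ket0$.
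\end{thm}

\begin{cor}\label{cor:examples}
There is a cocycle $\nu$ with $[\nu]\neq0$ and $H_\nu$ in the trivial phase for $G=\Z_3^2$ in every even dimension $d\geq6$, and for $G=\Z_3^3$ in every odd dimension $d\geq7$.
\end{cor}

\subsection{Why an \texorpdfstring{$E_8$}{E8} state appears}

We now give a heuristic explanation, which is not used in the proofs. On a closed oriented $(d+1)$-manifold, the integral of $P^1z$ agrees up to sign with that of $p_1z$ modulo $3$. Since $z$ is torsion, this integral vanishes. The argument uses that the Pontryagin class $p_1$ is integral, and on the lattice this integrality is supplied by a chiral state.

On the boundary of a $d$-dimensional sample, the defects dual to $z$ are two dimensional sheets. Suppose that we decorate each sheet with an $E_8$ state. The result is invertible, but it cannot be made symmetric on its own, because the phases in the superposition of all defect networks are inconsistent. The inconsistency is $\pm\frac13P^1z$, so it is exactly what the bulk $H_{\pm\nu}$ can absorb. Thus $H_\nu$ should have a symmetric invertible boundary. The coefficient of $P^1$ is the only model dependent quantity, and it can be measured in two dimensions by permuting three sheets.

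\section{Families of symmetry defects}\label{sec:families}

\subsection{Local families}

A \emph{mode} is a copy of $\ell^2(\N)$ with vacuum vector $\ket0$. We label modes by pairs $(w,m)\in(\bigoplus_{j\geq1}\Z)\times\N$. In dimension $d$, the mode $(w,m)$ is located at the site $(w_1,\dots,w_d)$. For a finite set $F$ of modes, let $\cH_F$ be their tensor product, and let $\fA=\bigcup_FB(\cH_F)$. All states and representations are assumed normal on each $B(\cH_F)$. The vacuum state is $\varphi$.

Let $P$ be a nonempty finite set. A \emph{coloring} is a map $\gamma\colon\Z^d\to P$, and we write $\gamma\approx\gamma'$ if two colorings differ at finitely many sites.

\begin{defn}\label{def:family}
A \emph{$P$-family} $\psi$ assigns a functional $\psi_{\gamma,\gamma'}$ on $\fA$ to each pair $\gamma\approx\gamma'$, subject to the following conditions.
\begin{enumerate}[label=(F\arabic*)]
\item For each $\approx$-class there are an irreducible representation of $\fA$ and unit vectors $\Omega_\gamma$ with $\psi_{\gamma,\gamma'}(a)=\langle\Omega_\gamma,a\Omega_{\gamma'}\rangle$.
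\item\label{F2} There is a \emph{range} $r\geq1$ with the following property. If $V$ is a finite set of sites, $a$ is supported in $V$, and $\gamma=\gamma'$ off $V$, then $\psi_{\gamma,\gamma'}(a)$ depends only on $a$ and on the restrictions of $\gamma,\gamma'$ to $V^{+r}$.
\item The assignment is periodic. There is a periodic set of \emph{active} modes, finite at each site, outside of which every $\Omega_\gamma$ is in the vacuum.
\end{enumerate}
We let $\cF_d(P)$ be the set of $P$-families.
\end{defn}

A pure state $\psi$ satisfying (F3) gives the \emph{constant} family $\psi_{\gamma,\gamma'}=\psi$. We write $\one$ for the constant family $\varphi$. The motivating example has $P=G$ and $\Omega_\gamma=\bigotimes_xU_x(\gamma(x))^*\Omega$, where $\Omega$ is invariant under an on-site symmetry $U$. A coloring then specifies a network of symmetry defects.

\begin{lem}\label{lem:constant}
If $\psi_{\gamma,\gamma'}(1)=1$ whenever $\gamma$ and $\gamma'$ differ at one site, then $\psi$ is constant.
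\end{lem}
\begin{proof}
We have $\Omega_\gamma=\Omega_{\gamma'}$ for all $\gamma\approx\gamma'$. By \ref{F2}, on a given operator we may replace $\gamma$ by a coloring that is $\approx$ to a fixed constant one.
\end{proof}

A map $f\colon P'\to P$ induces a pullback $(f^*\psi)_{\gamma,\gamma'}=\psi_{f\gamma,f\gamma'}$. Thus $\cF_d$ is a contravariant functor on nonempty finite sets. Evaluating it on the sets $[k]=\{0,\dots,k\}$ gives a simplicial set, which we also denote by $\cF_d$.

Let $\Delta_P$ be the functor $V\mapsto P^V$, and let $I=\Delta_{\{0,1\}}$. A \emph{background} is a quotient of a finite disjoint union of functors $\Delta_P$. A \emph{state over} a background $X$ is a natural transformation $X\to\cF_d$. It assigns a $P$-family $\psi^\sigma$ to each $\sigma\in X(P)$, and these families have a common range, period and set of active modes. We will use two kinds of examples.
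\begin{itemize}
\item A state over $\Delta_G/G$ is a $G$-family that is \emph{invariant}, meaning that $\psi_{g\gamma,g\gamma'}=\psi_{\gamma,\gamma'}$.
\item For a finite simplicial set $K$, let $\widehat K(V)$ be the set of pairs $(\sigma,\gamma)\in\coprod_kK_k\times[k]^V$ modulo $(\delta^*\sigma,\gamma)\sim(\sigma,\delta\gamma)$ for monotone $\delta$. States over $\widehat K$ are simplicial maps $K\to\cF_d$.
\end{itemize}
As for geometric realization, every element of $\widehat K(V)$ has a unique representative with $\sigma$ nondegenerate and $\gamma$ surjective. So subcomplexes give sub-backgrounds. In particular, $\partial\Delta^k$ gives the colorings by $[k]$ that omit a color.

\begin{defn}
A \emph{layer over $X$} of range $r$ consists of pairwise disjoint finite sets $F_x$ of modes located in $\{x\}^{+r}$, together with \emph{gates}
\[
u_x\colon X(\{x\}^{+r})\to U(\cH_{F_x}),
\]
all periodic in $x$. We allow $F_x=\emptyset$, in which case the gate is a phase. A \emph{circuit over $X$} is a finite sequence of layers.
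\end{defn}

An element $\sigma\in X(P)$ and a coloring $\gamma$ determine an element of each $X(\{x\}^{+r})$, and hence an ordinary circuit $c_\gamma$. If $\gamma\approx\gamma'$, then all but finitely many gates cancel in $c_\gamma^*ac_{\gamma'}$, so this product is an element of $\fA$. We define
\[
(c\psi)_{\gamma,\gamma'}(a)=\psi_{\gamma,\gamma'}(c_\gamma^*ac_{\gamma'}).
\]
This is again a state over $X$. Indeed, for (F1) we fix $\gamma_0$, compose the representation with $a\mapsto c_{\gamma_0}^*ac_{\gamma_0}$, and use the vectors $c_{\gamma_0}^*c_\gamma\Omega_\gamma$. Note that a circuit over a sub-background $A\subseteq X$ extends to $X$ by setting its gates equal to $1$ off $A$.

\subsection{Homotopies and circuits}

A \emph{homotopy} is a state over $X\times I$. We write its colorings as $(\gamma,t)$ with $t\colon\Z^d\to\{0,1\}$, so that its two ends are $t\equiv0$ and $t\equiv1$. It is \emph{relative to} $A\subseteq X$ if its restriction to $A\times I$ is pulled back from $A$.

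\begin{lem}\label{lem:sweep}
Two states $\psi,\psi'$ over $X$ are homotopic relative to $A$ if and only if $\psi'=c\psi$ for a circuit $c$ over $X$ whose gates equal $1$ on $A$.
\end{lem}
\begin{proof}
Given $c$, we get a homotopy by keeping the gates at $x$ exactly when $t(x)=1$.

Conversely, let $h$ be a homotopy of range $r$. List the residue classes of $\Z^d$ modulo $2r+1$ as $Z_1,\dots,Z_n$, and let $t_j$ be the indicator function of $Z_1\cup\dots\cup Z_j$. Freezing $t=t_j$ gives a state $h_j$ over $X$. It suffices to find a layer taking $h_{j-1}$ to $h_j$.

Fix $x\in Z_j$, $\sigma\in X(P)$ and a coloring $\gamma$. Put $t=t_{j-1}$ and $t'=t+1_{\{x\}}$. Let $F_x$ consist of the active modes in $\{x\}^{+r}$ and one inactive mode at $x$. By \ref{F2}, the vectors $\Omega_{\gamma,t}$ and $\Omega_{\gamma,t'}$ induce the same state on the modes outside $F_x$. Write the representation space as $\cH_{F_x}\otimes\cH'$. By irreducibility, the modes outside $F_x$ generate $B(\cH')$. The two vectors are therefore purifications of one state, so a partial isometry of $\cH_{F_x}$ takes the first to the second. Because of the inactive mode, both of their supports in $\cH_{F_x}$ have infinite codimension. Hence there is a unitary $u$ with $u\Omega_{\gamma,t}=\Omega_{\gamma,t'}$.

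This equation is equivalent to $h^\sigma_{(\gamma,t'),(\gamma,t)}(u)=1$. By \ref{F2} and naturality, its solutions depend only on $x$, on the values of $t$ on $\{x\}^{+2r}$, and on the element of $X(\{x\}^{+2r})$ determined by $\sigma$ and $\gamma$. Choose a solution for each $x\in Z_j$ and each such element, periodically in $x$, and choose $1$ whenever it is a solution. This gives a layer whose gates equal $1$ on $A$.

No other point of $Z_j$ lies in $\{x\}^{+2r}$. So for every finite $E\subset Z_j$, the product of the gates in $E$ takes $\Omega_{\gamma,t}$ to $\Omega_{\gamma,t+1_E}$. Taking $E$ large and applying \ref{F2} shows that the layer takes $h_{j-1}$ to $h_j$.
\end{proof}

\begin{facts}\label{facts}
The following operations preserve the homotopy class of a state $\psi$ over $X$, relative to any sub-background on which $\psi=\one$.
\begin{enumerate}
\item Renaming the active modes, periodically and within each site. This is a layer of gates that fix the vacuum.
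\item Passing to $\psi^p_{\gamma,\gamma'}=\psi_{\gamma p,\gamma'p}$, where $p\colon\Z^d\to\Z^d$ is a map with $p(x)-x$ periodic. The homotopy uses the color $\gamma(x)$ where $t(x)=0$ and the color $\gamma(p(x))$ where $t(x)=1$.
\end{enumerate}
\end{facts}

For a background $Y$, let $\cF_d^Y$ be the simplicial set whose $k$-simplices are the states over $\Delta_{[k]}\times Y$.

\begin{lem}\label{lem:kan}
For $A\subseteq Y$, the restriction $\cF_d^Y\to\cF_d^A$ is a Kan fibration. In particular, $\cF_d$ is a Kan complex. For a finite simplicial set $K$, two maps $K\to\cF_d$ are simplicially homotopic relative to a subcomplex $K'$ if and only if they are homotopic relative to $\widehat{K'}$ as states over $\widehat K$.
\end{lem}
\begin{proof}
Let $\Lambda\subset\Delta_{[k]}$ be the $i$th horn, which consists of the colorings that omit some color $j\neq i$. We must extend a state $\psi$ over $Z=(\Lambda\times Y)\cup(\Delta_{[k]}\times A)$ to $\Delta_{[k]}\times Y$. Let $q\colon\Delta_{[k]}\times Y\to Z$ replace the first coloring by the constant color $i$. Making this replacement only where $t=1$ defines a map $Z\times I\to Z$, so $\psi$ is homotopic to $(q^*\psi)|_Z$. By Lemma \ref{lem:sweep} they differ by a circuit over $Z$. Extend this circuit and apply it to $q^*\psi$.

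The two projections give a map $\widehat{K\times\Delta^1}\to\widehat K\times I$, so a homotopy of states gives a simplicial homotopy. Conversely, let $h$ be a simplicial homotopy from $f$ to $f'$. Lift $(f,h)$ along the fibration $\cF_d^I\to\cF_d\times\cF_d$, using the constant homotopy at the initial time and over $K'$. At the final time we obtain a homotopy of states from $f$ to $f'$.
\end{proof}

\subsection{From \texorpdfstring{$BG$}{BG} to symmetric circuits}

We take $BG$ to have $k$-simplices $[g_0:\dots:g_k]\in G^{k+1}/G$. An invariant $G$-family $\Psi$ defines a map $f_\Psi\colon BG\to\cF_d$, which sends such a simplex to the pullback of $\Psi$ along $i\mapsto g_i$.

\begin{prop}\label{prop:borel}
Let $K$ be the $3^d$-skeleton of $BG$. Suppose that $f_\Psi|_K$ is homotopic to the constant map at a state $\psi$. Then $\Psi=e\psi$ for a circuit $e$ over $\Delta_G/G$.
\end{prop}
\begin{proof}
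By Lemmas \ref{lem:kan} and \ref{lem:sweep}, $\Psi|_{\widehat K}=c\psi$ for a circuit $c$ over $\widehat K$. Divide $\Z^d$ into cubes of side $L$, ordered lexicographically. We take $L$ much larger than the range of $\Psi$ and the sum of the ranges of the layers of $c$. Let $p(x)$ be the lowest corner of the cube containing $x$.

Let $\gamma$ be a $G$-coloring, and consider a gate of $c$ that reads the colors in a ball $B$. Let $b_0<\dots<b_m$ be the cubes that meet $B$, and let $g_i$ be the value of $\gamma p$ on $b_i$. The simplex $[g_0:\dots:g_m]$, together with the coloring of $B\cap b_i$ by $i$, is an element of $\widehat K(B)$. It is unchanged when $\gamma$ is replaced by $g\gamma$. Evaluating each gate at this element defines a circuit $c^\flat$ over $\Delta_G/G$.

We claim that $\omega=(c^\flat)^{-1}\Psi^p$ equals $\psi$. Let $\gamma,\gamma'$ differ at a single site, in the cube $b$. List in order the values of $\gamma p$ on the $3^d$ cubes that touch or equal $b$. Insert the value of $\gamma'p$ on $b$ directly after that of $\gamma p$. This gives a simplex $\tau$ of $K$. Let $\eta$ color each of these cubes by its vertex in $\tau$, and color the other sites arbitrarily. Let $\eta'$ be the same coloring, except that it uses the inserted vertex on $b$.

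Deleting unused vertices does not change an element of $\widehat K$. So near $b$, the gates of $c^\flat$ for $\gamma,\gamma'$ are the gates of $c$ for $(\tau,\eta),(\tau,\eta')$. Also, near $b$ the colorings $\gamma p,\gamma'p$ are the images of $\eta,\eta'$ in $G$. By \ref{F2},
\[
\omega_{\gamma,\gamma'}(1)=(c^{-1}\Psi)^\tau_{\eta,\eta'}(1)=1.
\]
By Lemma \ref{lem:constant}, $\omega$ is constant. For a constant coloring, all of the simplices above are degeneracies of the vertex of $K$, so $\omega=\psi$. Finally, $\Psi^p$ and $\Psi$ are related by a circuit over $\Delta_G/G$, by Facts \ref{facts} and Lemma \ref{lem:sweep}.
\end{proof}

To return to spin systems, we superpose all colorings. A $G$-family $\Psi$ defines a state of the spins and the modes by
\[
\Sup(\Psi)\big(\kb\eta{\eta'}\otimes a\big)=|G|^{-|V|}\,\mathbb E_\zeta\,\Psi_{\eta\zeta,\eta'\zeta}(a).
\]
Here $\eta,\eta'$ color a finite set $V$, and $\zeta$ is a uniformly random coloring of its complement. A circuit $c$ over $\Delta_G$ gives a finite depth circuit $\hat c$ with the controlled gates $\sum_\gamma\kb\gamma\gamma\otimes u_x(\gamma)$. Directly from the definitions,
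\begin{equation}\label{eq:sup}
\Sup(c\psi)=\hat c\,(\ket+\otimes\psi)\qquad\text{for every constant family }\psi.
\end{equation}
If $c$ is a circuit over $\Delta_G/G$, then every gate of $\hat c$ commutes with the symmetry $\Lambda_g$.

\section{The spectrum of defects}\label{sec:spectrum}

\subsection{Stacking}

Let $J_n$ be the set of injections $\{1,\dots,n\}\times\N\to\N$, and let $\cO(n)(P)=J_n^P$. Composition of injections makes $\cO$ an operad. Each $\cO(n)$ is contractible with a free action of $\Sigma_n$, so $\cO$ is an $E_\infty$ operad.

Given $(\iota_p)_{p\in P}\in\cO(n)(P)$ and $P$-families $\psi^1,\dots,\psi^n$, we form their tensor product and rename its modes as follows. For the coloring $\gamma$, the mode $(w,m)$ of $\psi^i$ at the site $x$ becomes $(w,\iota_{\gamma(x)}(i,m))$. All other modes are put in the vacuum. The result is a family, since it is obtained from a fixed renaming by one layer of on-site permutations. The construction is natural in $P$, equivariant and associative. Hence $\cF_d$ is an $\cO$-algebra with unit $\one$.

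\begin{defn}
Let $\cF_d^\times$ be the union of the components of $\cF_d$ that are invertible under stacking. Let $\bF_d$ be the connective spectrum of this grouplike $\cO$-algebra (Theorem \ref{thm:stable}).
\end{defn}

\subsection{The top homotopy groups}

\begin{prop}\label{prop:top}
Let $d\geq1$. Then $\pi_k\bF_d=0$ for $k>d+1$, and $\pi_{d+1}\bF_d$ has at most one subgroup of order $3$.
\end{prop}
\begin{proof}
An element of $\pi_k\bF_d$ is represented by a $[k]$-family $\psi$ that agrees with $\one$ on pairs of colorings that omit a common color. Assume $k\geq d+1$. We first reduce $\psi$ to a family of phases, and then determine these phases.

Partition $\Z^d$ periodically into bricks $B_v\ni Lv$, indexed by the vertices $v$ of $\cT$. To do so, assign $x$ to a vertex with the largest barycentric coordinate at $x/L$. The distance between the bricks of non-adjacent vertices grows linearly with $L$, and we take it much larger than the range $r$. Let $p(x)=Lv$ for $x\in B_v$. By Facts \ref{facts} we may replace $\psi$ by $\psi^p$, which depends only on the brick colors $g(v)=\gamma(Lv)$.

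The bricks meeting a ball of radius $r$ are pairwise adjacent, so there are at most $d+1\leq k$ of them. The ball therefore omits a color, and by \ref{F2} every mode is in the vacuum. Thus $\psi^p_{g,g'}=e^{2\pi i\,\Phi(g,g')}\varphi$, where $\Phi(g,g')+\Phi(g',g'')=\Phi(g,g'')$.

For a finite set $S$ of vertices, let $g_S$ agree with $g$ on $S$ and equal $0$ elsewhere, and put
\[
f(S,g)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}\,\Phi(0,g_T).
\]
Recoloring one brick produces a phase that depends only on that brick and the adjacent ones. Hence $f(S,g)=0$ unless $S$ is a simplex of $\cT$. Also $f(S,g)=0$ unless $g$ takes all of the values $1,\dots,k$ on $S$, since otherwise every term omits a color. By M\"obius inversion and \ref{F2},
\[
\Phi(g,g')=\sum_S\big(f(S,g')-f(S,g)\big).
\]
If $k>d+1$, then $f=0$ and $\psi^p=\one$. This proves the first claim.

Now let $k=d+1$. Only \emph{rainbow} simplices contribute, meaning the $d$-simplices on which $g$ is a bijection onto $\{1,\dots,d+1\}$. Let $\epsilon(S,g)$ be the orientation of such a simplex when it is ordered by $g$. If $g$ omits the color $0$ and equals $j$ outside a finite set, then $\Phi(j,g)=0$, so $\sum_Sf(S,g)=0$. We apply this identity to two colorings.
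\begin{enumerate}
\item Color a $(d-1)$-simplex bijectively by the nonzero colors other than $j$, and color all other vertices by $j$. The rainbow simplices are the two that contain it, say $S$ and $S'$. So $f(S,g)=-f(S',g)$, and $\epsilon f$ takes the same value on both.
\item Start from a rainbow pair $(S,g)$ and two nonzero colors $i\neq j$. Change the color $j$ on $S$ to $i$, and color all vertices outside $S$ by $j$. The rainbow simplices are the two neighbors of $S$ across the faces opposite to the vertices colored $i$. Using (1) on both faces gives $f(S,g)=-f(S,(ij)g)$.
\end{enumerate}
It follows that $\epsilon f$ is a constant $\lambda\in\R/\Z$. Hence $\psi^p$ is determined by $\lambda$ and $L$, and we denote it by $\Psi_\lambda$. Its phase $\Phi(g,g')$ is $\lambda$ times the change in the signed number of rainbow simplices.

We claim that $\Psi_\lambda$ is null-homotopic only if $\lambda=0$. If it is null-homotopic, then Lemmas \ref{lem:kan} and \ref{lem:sweep} give $\Psi_\lambda=c\one$, where each gate of $c$ equals $1$ unless it sees all $d+2$ colors. Let $\ell_1,\dots,\ell_{d+1}$ be linear forms on $\R^d$ that span the dual space and sum to zero. Let $g(v)$ be an index maximizing $\ell_i(v)$. By Sperner's lemma, the signed number of rainbow simplices of $g$ is $\pm1$. Let $g'$ be obtained from $g$ by using the color $0$ on the bounded set $\{\max_i\ell_i\leq R\}$. For large $R$, no gate and no simplex sees all of the colors $1,\dots,d+1$ of $g'$. Thus $c_g$ and $c_{g'}$ have only trivial gates, and $0=\Phi(g,g')=\pm\lambda$.

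Any two elements of $\pi_{d+1}\bF_d$ can be treated with the same $L$. Addition is represented by stacking, which adds the parameters $\lambda$. So the two elements generate a subgroup that embeds in $\R/\Z$, and the second claim follows.
\end{proof}

\subsection{Domain walls and pumps}

Let $\cL_{d+1}\subset\cF_{d+1}^I$ consist of the homotopies with both ends equal to $\one$. The homotopies that start at $\one$ form a contractible $\cO$-algebra, with contraction $t\mapsto tt'$. By Lemma \ref{lem:kan}, this algebra fibers over $\cF_{d+1}$ with fiber $\cL_{d+1}$. Hence $\cL_{d+1}\simeq\Omega\cF_{d+1}$ as $\cO$-algebras.

Let $\theta$ be the indicator function of $\{x_{d+1}\geq0\}$. For $h\in\cL_{d+1}$, freezing $t=\theta$ produces a flat domain wall. By \ref{F2}, outside a slab around this wall every mode is in the vacuum, and changing a color does not change the vector $\Omega_{\gamma,\theta}$. Given colorings $\gamma\approx\gamma'$ of $\Z^d$, we extend them to be constant along the columns of a thick slab and equal to each other outside it. This defines a $d$-dimensional family $W(h)$, which does not depend on the extension. We do not change the labels of the modes, so $W\colon\cL_{d+1}\to\cF_d$ is a map of $\cO$-algebras. Its source is grouplike, so its image lies in $\cF_d^\times$.

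\begin{prop}\label{prop:pump}
The map $W$ induces surjections $\pi_{k+1}\bF_{d+1}\to\pi_k\bF_d$ for $k\geq0$, and they commute with the action of the stable homotopy groups of spheres.
\end{prop}
\begin{proof}
The last assertion holds because $W$ induces a map of spectra. For a grouplike $\cO$-algebra, the free homotopy classes of maps from $S^k$ split naturally as $\pi_0\oplus\pi_k$. So it suffices to show that for finite $K$, every map $\psi\colon K\to\cF_d^\times$ lifts along $W$ up to homotopy. We use Kitaev's pump.

Put $X=\widehat K$. Since $[K,\cF_d^\times]$ is a group, there are a state $\psi'$ and a circuit $c$ over $X$ with $\psi\otimes\psi'=c\one$. Let $X^{(2)}(V)=X(V\times\{0,1\})$, with its two projections $q_0,q_1\colon X^{(2)}\to X$. Reading the color at $(x,t(x))$ gives a homotopy between $q_0^*\psi$ and $q_1^*\psi$. Hence $q_0^*\psi'\otimes q_1^*\psi=b\one$ for a circuit $b$ over $X^{(2)}$.

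In dimension $d+1$, let $\psi_n$, $\psi_n'$ and $c_n$ be copies of $\psi$, $\psi'$ and $c$ that are placed at height $n$ and read the colors at height $n$. Let $b_n$ be a copy of $b$ that reads the colors at heights $n$ and $n+1$. We let it act on the modes of $\psi'_n$ and $\psi_{n+1}$, and on auxiliary modes of its own. Then
\[
c_n\one=\psi_n\otimes\psi'_n,\qquad b_n\one=\psi_n'\otimes\psi_{n+1}.
\]
Let $h$ be the state $(\bigotimes_nb_n)^{-1}(\bigotimes_nc_n)\one$, where the gates of $b_n$ and $c_n$ at $x\in\Z^d$ are kept exactly when $t(x,n)=1$. Both ends of $h$ equal $\one$. For $t=\theta$ only the circuits with $n\geq0$ remain, and they leave exactly $\psi_0$. So $W(h)$ is $\psi$ with its modes renamed.
\end{proof}

\section{Permutation defects of the \texorpdfstring{$E_8$}{E8} state}\label{sec:E8}

\subsection{The state}

Let $\cA$ be the $E_8$ conformal net (Theorem \ref{thm:net}). Removing $\pm1$ from the circle leaves two arcs. We parametrize each by $y\in\R$, with $y\to-\infty$ at the point $-1$, so that the dilations fixing $\pm1$ act on both arcs by the same translation. We label by $+$ the arc on which $y$ increases along the orientation, and by $-$ the other one. For a bounded interval $J\subset\R$, let $\cA^\pm(J)$ be the algebras of the corresponding subarcs. By the split property,
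\[
\mathcal B(J):=\cA^+(J)\vee\cA^-(J)\cong\cA^+(J)\,\bar\otimes\,\cA^-(J).
\]

\begin{lem}\label{lem:chain}
There are commuting type $\mathrm I_\infty$ factors $(\mathcal N_y)_{y\in\Z}$, translates of one another, such that for all integers $a<b$,
\[
\mathcal N_y\subseteq\mathcal B\big((y-1,y+1)\big),\qquad\mathcal B\big((a,b)\big)\subseteq\mathcal N_a\vee\dots\vee\mathcal N_b.
\]
\end{lem}
\begin{proof}
Let $I_y$ be the arc through $-1$ whose two endpoints have parameter $y$. Choose a type I factor $\cA(I_0)\subseteq\mathcal M_0\subseteq\cA(I_{1/2})$, and let $\mathcal M_y$ be its translates. Put $\mathcal N_y=\mathcal M_y\cap\mathcal M_{y-1}'$. These are commuting type I factors. They are infinite dimensional because $\mathcal N_y\supseteq\cA^+((y-\frac12,y))$.

By Haag duality and Theorem \ref{thm:net}(b), $\cA(I_b)\cap\cA(I_a)'=\mathcal B((a,b))$. This gives the first inclusion. It also gives $\mathcal B((a,b))\subseteq\mathcal M_b\cap\mathcal M_{a-1}'=\mathcal N_a\vee\dots\vee\mathcal N_b$.
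\end{proof}

Thus $\mathcal B$ is a chain with one mode per site. We place a copy $\cA^+_x\otimes\cA^-_x$ of this chain in each column $x$ of $\Z^2$. Let $\mathsf T$ be the automorphism that moves $\cA_x^+$ to $\cA^+_{x+1}$ and fixes each $\cA^-_x$. By Lemma \ref{lem:chain}, $\mathsf T^{\pm1}$ are normal, commute with translations, and enlarge supports by a bounded amount.

\begin{defn}
The \emph{$E_8$ state} is $\chi=\varphi\circ\mathsf T^{-1}$. We call the factors $\mathsf T(\mathcal N_{x,y})$ the \emph{dual sites}, so that $\chi$ is a pure product state on the dual sites.
\end{defn}

\begin{lem}
The state $\chi$ lies in $\cF_2^\times$.
\end{lem}
\begin{proof}
We use the swap trick of \cite{ANW}. Let $\mathsf S$ swap two copies of the system site by site. Then
\[
\mathsf T\otimes\mathsf T^{-1}=(\mathsf T\otimes\id)\,\mathsf S\,(\mathsf T^{-1}\otimes\id)\circ\mathsf S.
\]
The first three factors together act by commuting local unitaries, namely the images of the on-site swaps under $\mathsf T\otimes\id$. So $\mathsf T\otimes\mathsf T^{-1}$ is a periodic circuit, and $\varphi\circ\mathsf T$ is an inverse of $\chi$.
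\end{proof}

\subsection{The permutation defect}

Let $\Z_3$ act on three copies of the system by the on-site cyclic permutations $U_x(g)$. Let $\Psi$ be the $\Z_3$-family obtained from $\chi^{\otimes3}$ by applying the gates $U_x(\gamma(x))^*$. It is invariant because $\chi^{\otimes3}$ is.

\begin{prop}\label{prop:anomaly}
There is no circuit $e$ over $\Delta_{\Z_3}/\Z_3$ with $\Psi=e\chi^{\otimes3}$.
\end{prop}
\begin{proof}
Suppose that $e$ exists. We will use it to construct an invariant state on a strip, and then contradict the associator of the permutation defect.

Let $\Xi_0$ be the product of $\ket+$ on the spins, $\chi^{\otimes3}$, and the vacuum on any further modes used by $e$. Let $\hat U$ be the on-site circuit with gates $\sum_g\kb gg\otimes U_x(g)$. By \eqref{eq:sup} we have $\hat U^*\Xi_0=\hat e\,\Xi_0$, so $\hat U\hat e$ fixes $\Xi_0$. Let $\hat U_+$ and $\hat e_+$ retain only the gates in the columns $x\geq0$, and put $\Xi=\hat U_+\hat e_+\Xi_0$. The gates of $\hat e_+$ commute with $\Lambda_g$. Hence $\Xi$ is invariant under the automorphisms $\beta_g$ implemented by
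\[
\hat U_+\Lambda_g\hat U_+^*=\Lambda_g\otimes\bigotimes_{x\geq0}U(g),
\]
in which the permutation is restricted to a half-plane.

Far to the left and far to the right, $\Xi$ agrees with $\Xi_0$. So all dual sites, spins and further modes outside a wide vertical strip are in pure states. Let $\cC$ be the algebra of those inside the strip. It is a chain of type I factors indexed by $y\in\Z$, and it is preserved by $\beta_g$. The restriction $\xi$ of $\Xi$ to $\cC$ is pure and invariant. It factorizes over regions beyond a fixed distance, because $\Xi$ is the image of a product state under an automorphism of bounded spread.

One dual column is $(\cA_0^+)^{\otimes3}\otimes(\cA^-_{-1})^{\otimes3}$. There $\beta_g$ permutes the copies of $\cA_0^+$ and fixes the copies of $\cA^-_{-1}$. On the rest of $\cC$ it acts on-site. Let $g$ be the generator, and take $\rho$, $u$ and $\zeta$ from Theorem \ref{thm:net}(c), for an interval in the $+$ arc. Define a defect automorphism $\tilde\rho$ of $\cC$ as the tensor product of the following three maps:
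\begin{itemize}
\item $\rho$ on $(\cA_0^+)^{\otimes3}$,
\item the identity on $(\cA^-_{-1})^{\otimes3}$, and
\item the on-site action of $g$, restricted to $y\geq0$, on the rest of $\cC$.
\end{itemize}
Then $\tilde\rho$ is the identity far below and equals $\beta_g$ far above. Moreover $\tilde\rho^3=\Ad u$ and $\tilde\rho(u)=\zeta u$.

For $a$ supported far below and $b$ supported far above,
\[
\xi(\tilde\rho(ab))=\xi(a)\,\xi(\beta_g(b))=\xi(ab).
\]
By normality, the pure states $\xi\circ\tilde\rho$ and $\xi$ agree outside a finite interval $V$. An irreducible representation of $\cC$ is the tensor product of the defining representation of the type I factor $\cC_V$ with an irreducible representation of the outside algebra. The latter is determined by the restriction of any vector state. So $\xi\circ\tilde\rho$ and $\xi$ are unitarily equivalent, and a unitary $w$ implements $\tilde\rho$ in the GNS representation of $\xi$. By irreducibility, $w^3$ is a scalar multiple of $u$. Hence $\zeta u=wuw^*=u$, which contradicts $\zeta\neq1$.
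\end{proof}

Let $\alpha_1\in\pi_3\bS$ be an element of order $3$.

\begin{cor}\label{cor:alpha}
For every $d\geq2$ there is a class $\chi_d\in\pi_{d-2}\bF_d$ such that $\chi_d\alpha_1\neq0$ in $\pi_{d+1}\bF_d$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:pump}, it suffices to treat $d=2$ with $\chi_2=\chi$. Fix $\iota\in J_3$. Precomposing $\iota$ with the cyclic permutations gives an element of $\cO(3)(\Z_3)$, and $\Psi$ is the result of applying this element to $(\chi,\chi,\chi)$. Thus $f_\Psi$ factors as
\[
B\Z_3\to\cO(3)/\Sigma_3\to\cF_2^\times.
\]
By Theorem \ref{thm:stable}(b), $f_\Psi$ minus the constant map at $\chi^{\otimes3}$ is represented by a composite
\[
\Sigma^\infty B\Z_3\longrightarrow\bS\xrightarrow{\ \chi\ }\bF_2 .
\]
The source is connected, so the first map lifts to $\tau_{\geq1}\bS$. By Proposition \ref{prop:top}, the map $\tau_{\geq1}\bS\to\bF_2$ factors through $\tau_{\leq3}\tau_{\geq1}\bS$. This spectrum is the sum of a $2$-primary spectrum and $\Sigma^3H\Z_3$. Every map from $\Sigma^\infty B\Z_3$ to the first summand is null. On the second summand, the map to $\bF_2$ is determined by its effect on $\pi_3$, which is $\chi\alpha_1$.

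So if $\chi\alpha_1=0$, then $f_\Psi$ is homotopic to the constant map at $\chi^{\otimes3}$. Proposition \ref{prop:borel} then gives a circuit that Proposition \ref{prop:anomaly} excludes.
\end{proof}

\section{Trivializing group cohomology states}\label{sec:proofs}

\subsection{An exact symmetric circuit}

Let $C^n(P)$ be the group of functions $P^{n+1}\to\frac13\Z/\Z$, and let $Z^n(P)$ be the subgroup of cocycles. The complex $C^\bullet(P)$ is a resolution of $\Z_3$. Each simplicial group $k\mapsto C^n([k])$ is contractible, since functions extend by zero. So $Z^{d+1}$ is a model of $K(\Z_3,d+1)$, and restriction to nondecreasing tuples compares it with the usual one. An invariant element $\nu\in Z^{d+1}(G)$ gives a map $BG\to Z^{d+1}$ that represents $[\nu]$.

For $\nu\in Z^{d+1}(P)$, let $\kappa(\nu)$ be the $P$-family obtained by applying the phase gates \eqref{eq:gates} to $\one$. It does not depend on the base color $g_*$. Hence $\kappa\colon Z^{d+1}\to\cF_d^\times$ is a based simplicial map.

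\begin{proof}[Proof of Theorem \ref{thm:circuit}]
Coboundaries act by invariant gates, so we may assume that $\nu\in Z^{d+1}(G)$ and that it represents $P^1z$ with $\Z_3$ coefficients.

The source of $\kappa$ is $d$-connected, and $\pi_k\bF_d=0$ for $k>d+1$. Therefore $\kappa$ is determined up to homotopy by a homomorphism $\Z_3\to\pi_{d+1}\bF_d$, and it is induced by a map of spectra $\Sigma^{d+1}H\Z_3\to\bF_d$. By Proposition \ref{prop:top} and Corollary \ref{cor:alpha}, this homomorphism lands in the subgroup generated by $\chi_d\alpha_1$.

Now localize at $3$. The map $\chi_d\colon\Sigma^{d-2}\bS\to\bF_d$ factors through $\Sigma^{d-2}\tau_{\leq3}\bS$. By Theorem \ref{thm:stable}(c), there is a fiber sequence
\[
\Sigma^{d-3}H\Z_{(3)}\xrightarrow{\ P^1\ }\Sigma^{d+1}H\Z_3\xrightarrow{\ j\ }\Sigma^{d-2}\tau_{\leq3}\bS_{(3)},
\]
in which $j$ sends a generator to $\pm\alpha_1$. Comparing the maps on $\pi_{d+1}$, we see that the localization of $\kappa$ is a multiple of $\chi_d\circ j$. In particular, it annihilates $P^1z$.

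Let $K$ be the $3^d$-skeleton of $BG$. Since $K$ is finite, we have shown that $f_{\kappa(\nu)}|_K$ vanishes in $[K,\cF_d^\times]\otimes\Z_{(3)}$. This class is also killed by $3$, because it factors through $\Sigma^{d+1}H\Z_3$. Hence it vanishes in $[K,\cF_d^\times]$.

By Proposition \ref{prop:borel}, $\kappa(\nu)=e\one$ for a circuit $e$ over $\Delta_G/G$. By \eqref{eq:sup}, the circuit $\hat e$ takes $\ket+\otimes\varphi$ to $D_\nu\ket+\otimes\varphi$, and its gates are invariant.
\end{proof}

\subsection{A gapped path with finite dimensional sites}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\hat e$ be the circuit just constructed. We group the sites into blocks so that it becomes translation invariant, and we regard each block as a site. Let $\Theta$ be the product state $\ket+\otimes\varphi$. Let $n_x$ be the projection onto the orthogonal complement of its vector on the block $x$. The circuit $s=D_\nu^{-1}\hat e$ fixes $\Theta$.

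We first truncate the modes. Up to translation, the gates of $e$ take finitely many values $u$. Let $\Pi_m$ project each mode onto its first $m$ basis vectors. Let $u_m$ be a unitary polar part of $\Pi_mu\Pi_m$ on the range of $\Pi_m$, extended by the identity. Then $u_m\to u$ and $u_m^*\to u^*$ strongly. Replacing each $u$ by $u_m$ gives a circuit $\hat e_m$ with invariant gates, which restricts to the system with finite dimensional modes. Put $s_m=D_\nu^{-1}\hat e_m$.

There is a finite set $Y\ni0$, independent of $m$, such that $s_mn_xs_m^*$ and $s_m^*n_xs_m$ are supported in $x+Y$. Each of these operators involves finitely many gates, so
\[
\varepsilon_m=\max\big\{\Theta(s_mn_xs_m^*),\ \Theta(s_m^*n_xs_m)\big\}\longrightarrow0 .
\]
On the finite dimensional system, consider
\[
H(\mu)=(1-\mu)\sum_xn_x+\mu\sum_xs_mn_xs_m^*,\qquad0\leq\mu\leq1.
\]

Suppose first that $\mu\leq\frac12$. Let $Q_x$ project onto the orthogonal complement of the product vector on $x+Y$, and put $h_x=s_mn_xs_m^*$. Since $h_x$ is a projection, $\|h_x(1-Q_x)\|^2=\Theta(h_x)\leq\varepsilon_m$. We may write $H(\mu)=\sum_x(k_x+v_x)$, where
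\[
k_x=\frac{1-\mu}{|Y|}\sum_{y\in x+Y}n_y+\mu\,Q_xh_xQ_x,\qquad v_x=\mu\,(h_x-Q_xh_xQ_x).
\]
These terms satisfy
\[
\frac1{2|Y|}\,Q_x\leq k_x\leq Q_x,\qquad\|v_x\|\leq2\sqrt{\varepsilon_m}.
\]
The constants in Theorem \ref{thm:gap} do not depend on $m$. So for $m$ large, $H(\mu)$ has a unique ground state and a uniform gap on large tori. For $\mu\geq\frac12$, the same argument applies to $s_m^*H(\mu)s_m$, with $h_x=s_m^*n_xs_m$ and with $\mu$ and $1-\mu$ exchanged.

Fix such an $m$. Then $D_\nu H(\mu)D_\nu^*$ is a uniformly gapped path from $\sum_xD_\nu n_xD_\nu^*$ to $\sum_x\hat e_mn_x\hat e_m^*$. Its terms are invariant, since $\Ad D_\nu$ and $\Ad\hat e_m$ commute with the symmetry. Next, we deform each $u_m$ to the identity. This deforms $\hat e_m$ through invariant circuits without changing the spectrum, and it ends at $\sum_xn_x$.

Finally, $\sum_xn_x$ and $H_0+H_{\rm anc}$ have the same unique ground state, with energy zero and gap at least $1$. The straight line between them has the same properties. Its conjugate by $D_\nu$ joins $\sum_xD_\nu n_xD_\nu^*$ to $H_\nu+H_{\rm anc}$. Concatenating these paths proves the theorem.
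\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
The ring $H^*(\Z_3^n,\Z_3)$ is the tensor product of an exterior algebra on classes $a_i$ of degree $1$ and a polynomial algebra on their Bocksteins $b_i=\beta a_i$. We have $P^1a_i=0$ and $P^1b_i=b_i^3$. Bocksteins and their products are reductions of integral classes. Also, $\frac13y\neq0$ in $H^{d+1}(G,\R/\Z)$ whenever $\beta y\neq0$, because $\beta y$ is the reduction of the image of $\frac13y$ in $H^{d+2}(G,\Z)$.

For $G=\Z_3^2$ and $d=6$, take $z$ with reduction $\beta(a_1a_2)=b_1a_2-a_1b_2$. Then
\[
P^1z=b_1^3a_2-a_1b_2^3,\qquad\beta P^1z=b_1^3b_2-b_1b_2^3\neq0 .
\]
For $G=\Z_3^3$ and $d=7$, take $z$ with reduction $\beta(a_1a_2a_3)$. The coefficient of $a_3$ in $\beta P^1z$ is again $b_1^3b_2-b_1b_2^3$. In both cases $\beta P^1(b_1^kz)=b_1^k\,\beta P^1z\neq0$, which gives an example in dimension $d+2k$. Now apply Theorem \ref{thm:main}.
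\end{proof}

\begin{rem}
The six dimensional example is the model with nine states per site and cocycle
\[
\nu=\tfrac13\,(b_1^3a_2-a_1b_2^3).
\]
Here $a_i$ may be represented by the $i$th coordinate of $\Z_3^2$, and $b_i$ by the carry in adding two $i$th coordinates.
\end{rem}

\section{Discussion}

We have shown that a nonzero group cohomology class can describe the trivial phase. As a result, no invariant of gapped symmetric phases can recover the class of $\nu$ from $H_\nu$ for all finite groups once $d\geq6$. In particular, the indices of \cite{Oga,Sop21} have no such extension to these dimensions. The mechanism is a relation between phases of different dimensions, in which the permutation defect of a planar chiral state forces a six dimensional model to be trivial.

It would be interesting to know whether the infinite dimensional ancillas in Theorem \ref{thm:circuit} are necessary. Our construction uses a chiral state with no correlations beyond a finite distance, and we know of no such state with finite dimensional sites. It is therefore possible that exact finite dimensional circuits distinguish models that are connected by a gapped path.

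The cobordism classification predicts further trivial classes, at larger primes and from higher Steenrod operations. We expect that these require invertible states in six and more dimensions in place of $\chi$. Propositions \ref{prop:borel}, \ref{prop:top} and \ref{prop:pump} and the truncation argument are not specific to the prime $3$, so the main task would be to construct these states and compute their permutation defects.

\appendix
\section{Results quoted from the literature}\label{app}

\subsection{Conformal nets}

\begin{thm}\label{thm:net}
The conformal net $\cA$ of the $E_8$ lattice acts on a separable Hilbert space, is M\"obius covariant and Haag dual, and has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If the closure of an arc $I$ lies in the interior of an arc $I'$, then there is a type I factor between $\cA(I)$ and $\cA(I')$. In particular, the algebras of arcs with disjoint closures generate their spatial tensor product.
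\item If four points cut the circle into consecutive arcs $I_1,\dots,I_4$, then
\[
(\cA(I_1)\vee\cA(I_3))'=\cA(I_2)\vee\cA(I_4).
\]
\item Remove a point to obtain an oriented line, and let $J$ be a bounded interval in it. There is an automorphism $\rho$ of the union of the local algebras of $\cA^{\otimes3}$ that preserves $\cA^{\otimes3}(J')$ for all intervals $J'\supseteq J$. It is the identity to the left of $J$ and the cyclic permutation to the right of $J$. Moreover, $\rho^3=\Ad u$ for a unitary $u\in\cA^{\otimes3}(J)$, and $\rho(u)=\zeta u$ for a scalar $\zeta\neq1$.
\end{enumerate}
\end{thm}

Parts (a) and (b) are the split property and the statement that the $\mu$-index is $1$; see \cite{KLM,DX}. For part (c), M\"uger \cite{Mug} shows that the twisted endomorphisms of such a net have exactly one simple class for each group element, and that it is invertible. The scalar $\zeta$ is the class of their associator in $H^3(\Z_3,U(1))\cong\Z_3$. Bischoff \cite{Bis} shows that for the cyclic permutation of three copies, this class is nontrivial exactly when the central charge is not divisible by $24$. Here the central charge is $8$.

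\subsection{Stable homotopy theory}

We write $\bS$ for the sphere spectrum, $HA$ for an Eilenberg--MacLane spectrum, and $\tau$ for Postnikov truncations.

\begin{thm}[\cite{May,BE,Toda}]\label{thm:stable}
Let $\cO$ be an $E_\infty$ operad.
\begin{enumerate}[label=(\alph*)]
\item A grouplike $\cO$-algebra $Y$ is functorially the zeroth space of a connective spectrum $\mathbf Y$. The spectrum of $\Omega Y$ is $\tau_{\geq0}\Sigma^{-1}\mathbf Y$.
\item The free algebra $\coprod_n\cO(n)/\Sigma_n$ on a point has group completion $\Omega^\infty\bS$. Thus the map from it to $Y$ determined by a point $y$ factors through the map of spectra $\bS\to\mathbf Y$ representing $y$.
\item We have $\pi_1\bS=\pi_2\bS=\Z/2$ and $\pi_3\bS=\Z/24$. The spectrum $\tau_{\leq3}\bS_{(3)}$ is the fiber of $P^1\colon H\Z_{(3)}\to\Sigma^4H\Z_3$.
\end{enumerate}
\end{thm}

\subsection{Stability of the gap}

The following is a special case of \cite[Thm.~2]{Yar}. In the terminology of that paper, $Q_x$ is the classical interaction, $k_x-Q_x$ is the relatively bounded perturbation, with relative bound $1-c$, and $v_x$ is the bounded perturbation.

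\begin{thm}\label{thm:gap}
For every $d$, every finite $Y\subset\Z^d$ and every $0<c<1$, there are $\delta,\Gamma>0$ with the following property. Take any site Hilbert space with a chosen unit vector, and let $Q_x$ project onto the orthogonal complement of the product vector on $x+Y$. Let $k_x$ and $v_x$ be translation covariant self-adjoint operators on $x+Y$ such that $cQ_x\leq k_x\leq Q_x$ and $\|v_x\|\leq\delta$. Then on all sufficiently large periodic cubes, $\sum_x(k_x+v_x)$ has a unique ground state and a gap of at least $\Gamma$.
\end{thm}

\begin{thebibliography}{CGLW13}
\bibitem[ANW11]{ANW} P.~Arrighi, V.~Nesme, R.~Werner, \emph{Unitarity plus causality implies localizability}, J. Comput. System Sci. 77 (2011), 372--378.
\bibitem[BE74]{BE} M.~G.~Barratt, P.~J.~Eccles, \emph{$\Gamma^+$-structures I: a free group functor for stable homotopy theory}, Topology 13 (1974), 25--45.
\bibitem[Bis20]{Bis} M.~Bischoff, \emph{A remark about the anomalies of cyclic holomorphic permutation orbifolds}, Internat. J. Math. 31 (2020).
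\bibitem[BDDC26]{BDDC} A.~Bols, W.~De~Roeck, M.~De~Wilde, B.~de~O.~Carvalho, \emph{A complete classification of 2d symmetry protected states with symmetric entanglers}, arXiv:2603.09959.
\bibitem[CGLW13]{CGLW} X.~Chen, Z.-C.~Gu, Z.-X.~Liu, X.-G.~Wen, \emph{Symmetry protected topological orders and the group cohomology of their symmetry group}, Phys. Rev. B 87 (2013), 155114.
\bibitem[CLV14]{CLV} X.~Chen, Y.-M.~Lu, A.~Vishwanath, \emph{Symmetry-protected topological phases from decorated domain walls}, Nat. Commun. 5 (2014), 3507.
\bibitem[CGT25]{CGT} A.~M.~Czajka, R.~Geiko, R.~Thorngren, \emph{Anomalies on the lattice, homotopy of quantum cellular automata, and a spectrum of invertible states}, arXiv:2512.02105.
\bibitem[DX06]{DX} C.~Dong, F.~Xu, \emph{Conformal nets associated with lattices and their orbifolds}, Adv. Math. 206 (2006), 279--306.
\bibitem[EN14]{EN} D.~V.~Else, C.~Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B 90 (2014), 235137.
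\bibitem[FH21]{FH} D.~S.~Freed, M.~J.~Hopkins, \emph{Reflection positivity and invertible topological phases}, Geom. Topol. 25 (2021), 1165--1330.
\bibitem[GJF19]{GJF} D.~Gaiotto, T.~Johnson-Freyd, \emph{Symmetry protected topological phases and generalized cohomology}, J. High Energy Phys. 2019, arXiv:1712.07950.
\bibitem[JST26]{JST} C.~Jones, N.~Sopenko, R.~Thorngren, \emph{Quantum cellular automata and invertible phases of matter}, arXiv:2608.26456.
\bibitem[Kap14]{Kap} A.~Kapustin, \emph{Symmetry protected topological phases, anomalies, and cobordisms: beyond group cohomology}, arXiv:1403.1467.
\bibitem[KVW24]{KVW} K.~Kawagoe, S.~Vadnerkar, D.~Wallick, \emph{An operator algebraic approach to symmetry defects and fractionalization}, arXiv:2410.23380.
\bibitem[KLM01]{KLM} Y.~Kawahigashi, R.~Longo, M.~M\"uger, \emph{Multi-interval subfactors and modularity of representations in conformal field theory}, Comm. Math. Phys. 219 (2001), 631--669.
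\bibitem[Kit13]{Kit} A.~Kitaev, \emph{On the classification of short-range entangled states}, talk at the Simons Center, 2013.
\bibitem[Kub25]{Kub} Y.~Kubota, \emph{Stable homotopy theory of invertible gapped quantum spin systems I: Kitaev's $\Omega$-spectrum}, arXiv:2503.12618.
\bibitem[May72]{May} J.~P.~May, \emph{The geometry of iterated loop spaces}, Lecture Notes in Math. 271, Springer, 1972.
\bibitem[M\"ug05]{Mug} M.~M\"uger, \emph{Conformal orbifold theories and braided crossed $G$-categories}, Comm. Math. Phys. 260 (2005), 727--762.
\bibitem[Oga21]{Oga} Y.~Ogata, \emph{An $H^3(G,\mathbb T)$-valued index of symmetry-protected topological phases with on-site finite group symmetry for two-dimensional quantum spin systems}, Forum Math. Pi 9 (2021), e13.
\bibitem[STZ26]{STZ} S.~Saito, Y.~Tachikawa, Y.~Zhang, \emph{Bosonic SPT and invertible phases and its relation to Steenrod's problem}, arXiv:2607.14662.
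\bibitem[Sop21]{Sop21} N.~Sopenko, \emph{An index for two-dimensional SPT states}, J. Math. Phys. 62 (2021), 111901.
\bibitem[Sop24]{Sop24} N.~Sopenko, \emph{An index for invertible phases of two-dimensional quantum spin systems}, preprint, 2024.
\bibitem[Tho54]{Tho} R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954), 17--86.
\bibitem[Tod62]{Toda} H.~Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud. 49, Princeton, 1962.
\bibitem[Yar06]{Yar} D.~A.~Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of classical lattice systems}, Comm. Math. Phys. 261 (2006), 799--819.
\end{thebibliography}
\end{document}
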